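\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}
\newtheorem{construction}[thm]{Construction}
\numberwithin{equation}{section}

\def\P{\mathbb{P}}
\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\cO{\mathcal{O}}
\def\cH{\mathcal{H}}
\def\cC{\mathcal{C}}
\def\an{\mathrm{an}}
\def\id{\mathrm{id}}
\def\Bin{B_{\mathrm{in}}}
\def\Bout{B_{\mathrm{out}}}

\begin{document}

\title[Log rational connectedness and analytic affine space]{Log rationally connected varieties contain analytic affine space}
\author{Claude}
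\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth quasiprojective variety of dimension $n\ge 3$ over an algebraically closed complete non-archimedean field of characteristic zero is log rationally connected if and only if its analytification has an open subset isomorphic to the whole affine $n$-space. This gives an analytic form of Castelnuovo's rationality criterion in higher dimension, for both projective and open varieties.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

By Castelnuovo's theorem, three properties of a smooth complex projective surface are equivalent: it carries no pluri one forms, it is rationally connected, and it has an open subset isomorphic to the affine plane. The last property is rationality. From dimension three on it is strictly stronger than rational connectedness \cite{AM,CG}.

For open varieties, rational curves are replaced by \emph{log rational curves}: nonconstant morphisms $\gamma:\P^1\to X$ to a pair $(X,D)$ with $\gamma^{-1}(D)\subset\{\infty\}$. The pair is \emph{log rationally connected} if a family of such curves joins two general points. Building on Keel--McKernan \cite{KM} and on work of Miyanishi and Tsunoda, Zhu extended the equivalence of the first two properties to open surfaces.

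\begin{thm}[\cite{Zhu}]\label{thm:zhu}
A complex projective log smooth surface pair $(X,D)$ is log rationally connected if and only if $H^0(X,\Omega^1_X(\log D)^{\otimes m})=0$ for all $m\ge1$.
\end{thm}

Here the third property is lost already in dimension two. For instance, the complement of a smooth conic in $\P^2$ is log rationally connected, but it is not simply connected and so contains no Zariski open affine plane.

In this paper we show that the third property returns in non-archimedean analytic geometry, and that it characterizes log rational connectedness. Let $K$ be a field which is complete for a nontrivial non-archimedean absolute value. We write $\A^{n,\an}$ for the analytic affine space over $K$, the union of the polydiscs of all radii.

\begin{thm}[Analytic log Castelnuovo criterion]\label{thm:main}
Suppose that $K$ is algebraically closed of characteristic zero. Let $(X,D)$ be a projective log smooth pair of dimension $n\ge3$ over $K$, with interior $U=X-D$. The following are equivalent:
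\begin{enumerate}
\item $(X,D)$ is log rationally connected;
\item $U^{\an}$ has an open subspace isomorphic to $\A^{n,\an}$;
\item for every line bundle $A$ on $X$, we have $H^0(X,\Omega^1_X(\log D)^{\otimes m}\otimes A)=0$ for $m\gg0$.
\end{enumerate}
For $n=2$ the same holds with $(2)$ replaced by the existence of an \'etale morphism $\A^{2,\an}\to U^{\an}$.
\end{thm}

The main point is $(1)\Rightarrow(2)$, and it needs no assumption on $K$ once it is stated in terms of very free curves. A log rational curve $\gamma$ is \emph{very free} if $\gamma^*T_X(-\log D)$ is ample. Over an algebraically closed field of characteristic zero, such a curve exists exactly when $(X,D)$ is log rationally connected \cite[Prop.~2.7]{CZ}.

\begin{thm}\label{thm:embed}
Let $K$ be arbitrary, and let $(X,D)$ be a projective log smooth pair of dimension $n\ge2$ with a very free log rational curve defined over $K$. Then there is an \'etale morphism $\A^{n,\an}\to U^{\an}$. If $n\ge3$, there is an open immersion $\A^{n,\an}\hookrightarrow U^{\an}$.
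\end{thm}

For empty boundary we obtain the following.

\begin{corollary}\label{cor:proj}
Let $X$ be a smooth projective variety of dimension $n$ over $K$.
\begin{enumerate}
\item If $K$ is algebraically closed of characteristic zero, then $X$ is rationally connected if and only if $X^{\an}$ contains $\A^{n,\an}$ as an open subspace. For $n\ge3$ this subspace can be chosen to contain any given finite subset of $X(K)$.
\item If $K$ is a finite extension of $\Q_p$ and $n\ge3$, then $X^{\an}$ contains $\A^{n,\an}$ as an open subspace if and only if $X$ is geometrically rationally connected and $X(K)\ne\emptyset$.
\end{enumerate}
\end{corollary}

Thus over $\C_p$ every smooth cubic or quartic threefold contains the analytic affine three-space, and so does the Artin--Mumford threefold.

The idea of Theorem \ref{thm:embed} is as follows. A thin tube around a very free curve is a small deformation of a tube around a line in $\A^n$. The latter contains a copy of $\A^{n,\an}$, namely the attracting basin of a H\'enon map. One cannot expect to undo the deformation, since the neighbourhood of a very free curve detects irrationality; compare \cite{IN}. We show instead that the inverse H\'enon map lifts to an embedding of \emph{another} deformed tube, with a deformation that is no larger (Lemma \ref{lem:key}). Iterating gives an increasing sequence of polydiscs whose union is an affine space. This is done in Sections \ref{sec:tubes} and \ref{sec:curves}. The implications $(2)\Rightarrow(3)\Rightarrow(1)$ are proved in Sections \ref{sec:tensors} and \ref{sec:jets}.

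\begin{remark}{\ }
\begin{enumerate}
\item The closest earlier results are over $\C$. Buzzard--Lu \cite{BL} study surfaces dominated by $\C^2$. Campana--Winkelmann \cite{CW} construct dense entire curves on rationally connected manifolds, and Han \cite{Han} extends this to $\A^1$-connected varieties. Over $\C$ the existence of an \'etale map from $\C^n$ does not imply rational connectedness, as abelian varieties show.

\item Copies of affine space arising as attracting basins go back to Fatou and Bieberbach. The limit argument in Proposition \ref{prop:tube} is the ultrametric form of those in \cite{RR,Wold}, and the factorization in Lemma \ref{lem:key} is modelled on Forstneri\v c's splitting lemma \cite[Theorem 4.1]{For}. For non-archimedean H\'enon maps see \cite{ADP}. Section \ref{sec:tensors} uses the non-archimedean lemma on the logarithmic derivative, as in \cite{CR}.

\item For $D=\emptyset$, the equivalence of $(1)$ and $(3)$ is essentially the criterion of Campana--Demailly--Peternell \cite{CDP}. For pairs it is predicted by Campana's theory of slope rational connectedness \cite{Cam}. We need it only to close the cycle of implications, and deduce it from the method by which Chen--Tseng \cite{CT} prove log bend and break.

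\item Theorem \ref{thm:main} applies to semisimple groups \cite{CZ}, and to the smooth loci of klt Fano varieties by \cite{KM,Xu}. Section \ref{sec:eg} gives an affine example in terms of entire functions.

\item Our maps are in general transcendental, and we do not decide whether rationally connected varieties are unirational. We also leave open whether an open immersion exists for every log rationally connected surface $U$, although Theorem \ref{thm:embed} gives one for $U\times\A^1$. For surfaces, Theorem \ref{thm:zhu} allows one to drop $A$ from $(3)$; our argument does not do this in higher dimension.
\end{enumerate}
\end{remark}

\begin{notation}
Varieties are geometrically integral. A pair $(X,D)$ is log smooth if $X$ is smooth and $D=\sum D_i$ is a reduced divisor, possibly empty, whose components are smooth and meet transversally.

Analytic spaces are rigid analytic spaces, and their points are taken with values in $\overline K$. Berkovich points \cite{Ber} appear only in Section \ref{sec:tensors}. A separated \'etale morphism which is injective on points is an open immersion. Since $\A^{n,\an}$ has no boundary, the maps in Theorem \ref{thm:embed} are also \'etale maps, respectively open immersions, in Berkovich's sense.

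We write $K^\circ$ for the valuation ring, $|\cdot|$ for the maximum norm of a vector, and $B(r)$ for the closed polydisc of radius $r$ about $0\in\A^{n,\an}$. For an affinoid $Z$, the ring of functions bounded by $1$ is $\cO^\circ(Z)$. Two maps $Z\to\A^{n,\an}$ are \emph{congruent modulo} $\delta\in K$ if their difference lies in $\delta\,\cO^\circ(Z)^n$.
\end{notation}

\section{Tubes}\label{sec:tubes}

Let $n\ge2$. Fix $t\in K$ with $0<|t|<1$, and put $\delta=t^3$. In coordinates $(u,y)=(u,y_1,\dots,y_{n-1})$ on $\A^{n,\an}$, set
\[
B=\{|u|\le1,\ |y|\le1\},\qquad V=\{|u|\ge1,\ |y|\le|u|\},\qquad S=B\cap V.
\]
Then $B\cup V$ is the affine part of a neighbourhood of the line $\{y=0\}$ in $\P^n$. By successive approximation, a map defined on $B$ or on $S$ which is congruent to the identity modulo $\delta$ is an automorphism of that space, and its inverse is also congruent to the identity. The same holds with $t$ in place of $\delta$.

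\begin{definition}\label{def:tube}
A \emph{tube} in a separated analytic space $M$ is a triple $(\alpha,\beta,\theta)$, where $\alpha:B\to M$ and $\beta:V\to M$ are \'etale, $\theta:S\to S$ is congruent to the identity modulo $\delta$, and $\beta|_S=\alpha\circ\theta$. The tube is \emph{embedded} if $\alpha$ and $\beta$ are injective and $\beta^{-1}(\alpha(B))=S$.
\end{definition}

\begin{proposition}\label{prop:tube}
If $(\alpha,\beta,\theta)$ is a tube in $M$, there is an \'etale morphism $F:\A^{n,\an}\to M$ whose image contains $\alpha(B(|t|))$. If the tube is embedded, $F$ can be taken to be an open immersion.
\end{proposition}

We use the H\'enon map
\[
H(u,y)=(ty_{n-1},\ tu-y_{n-1}^2,\ y_1,\dots,y_{n-2}).
\]
It has coefficients in $K^\circ$ and fixes the origin. Its linear part permutes the coordinates cyclically, with weights whose product is $t^2$. Hence
\begin{equation}\label{eq:Hn}
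H^n(x)=t^2x+(\text{terms of degree}\ge2\text{ with coefficients in }K^\circ).
\end{equation}

\begin{lemma}\label{lem:key}
For every tube $(\alpha,\beta,\theta)$ in $M$ there are a tube $(\alpha',\beta',\theta')$ in $M$ and a map $h:B\to B$ such that
\[
\alpha=\alpha'\circ h,\qquad h\equiv H \pmod\delta.
\]
If the first tube is embedded, so is the second.
\end{lemma}

\begin{proof}
The inverse of $H$ is $G=(p,y_2,\dots,y_{n-1},v)$, where
\[
v=t^{-1}u,\qquad p=t^{-1}y_1+t^{-3}u^2,\qquad\text{so that}\qquad v^2=tp-y_1 .
\]
Cover $B$ by the affinoids
\[
\Bin=B\cap\{|p|\le1\},\qquad \Bout=B\cap\{|p|\ge1\}.
\]
On $B$ we have $|v|^2\le\max(|p|,1)$. Together with $H(B)\subset B$, this shows that $G$ maps $\Bin$ isomorphically onto $B$, maps $\Bin\cap\Bout$ isomorphically onto $S$, and maps $\Bout$ into $V$. On $V$ we have $|p|=|t|^{-3}|u|^2$. Hence
\begin{equation}\label{eq:GV}
G(V)\subset V-S,\qquad S\subset\Bout .
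\end{equation}

\emph{Step 1: splitting functions.} In this step and the next, we use $G$ to identify $\Bin$ with $B$, and $\Bin\cap\Bout$ with $S$. Then
\[
\cO^\circ(S)=K^\circ\langle p^{\pm1},y_2,\dots,y_{n-1},v\rangle
=K^\circ\langle p^{\pm1},y\rangle[v]/(v^2-tp+y_1).
\]
So every $g\in\cO^\circ(S)$ has a unique expansion
\[
g=\sum_{j\in\Z}\bigl(a_j(y)+v\,b_j(y)\bigr)p^j,
\]
with $a_j,b_j\in K^\circ\langle y\rangle$ tending to zero. Let $g^+$ and $g^-$ be the sums over $j\ge0$ and over $j<0$. Both operations are $K^\circ$-linear endomorphisms of $\cO^\circ(S)$, and $g^+$ extends to an element of $\cO^\circ(\Bin)$.

The functions $w=1/p$ and $z=v/p$ are bounded by $1$ on $\Bout$. Let $R$ be the image of the natural map $K^\circ\langle u,y,w,z\rangle\to\cO(\Bout)$. This map becomes surjective after inverting $t$. So $R$ is a bounded open subring with $R[1/t]=\cO(\Bout)$, and it is $\delta$-adically complete and separated. The series $g^-$ defines an element of the ideal $I=wR+zR$. Although $|v|$ exceeds $1$ on part of $\Bout$, we have
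\begin{equation}\label{eq:vI}
vI\subset R,\qquad\text{because}\qquad vw=z,\quad vz=t-y_1w .
\end{equation}

\emph{Step 2: splitting $\theta$.} Write $\theta=\id+\varphi$. The map
\[
f\longmapsto-\bigl(\varphi\circ(\id+f)\bigr)^-
\]
sends $\delta\,\cO^\circ(S)^n$ to itself and contracts distances by the factor $|\delta|$. Let $f=(f_0,\dots,f_{n-1})$ be its fixed point. Each $f_i$ extends to an element of $\delta I$, and
\begin{equation}\label{eq:split}
\theta\circ(\id+f)=\sigma,\qquad\text{where}\quad\sigma=\id+\bigl(\varphi\circ(\id+f)\bigr)^+ .
\end{equation}
The map $\sigma$ extends to an automorphism of $B$, congruent to the identity modulo $\delta$.

\emph{Step 3: the outer factor is an automorphism.} Regard the $f_i$ as functions on $\Bout$, and put $\tau=H\circ(G+f):\Bout\to\A^{n,\an}$. Then $\tau^*p=p+f_0$, $\tau^*v=v+f_{n-1}$, and
\begin{align*}
\tau^*u&=u+tf_{n-1},\\
\tau^*y_1&=y_1+tf_0-2vf_{n-1}-f_{n-1}^2,\\
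\tau^*y_j&=y_j+f_{j-1}\qquad(2\le j\le n-1).
\end{align*}
By \eqref{eq:vI}, $\tau^*$ changes $u$, $y$ and $p$ by elements of $\delta R$. So $\tau$ maps $\Bout$ to itself and preserves $|p|$. Moreover
\[
\tau^*w=\frac{w}{1+wf_0}\in w+\delta R,\qquad
\tau^*z=\frac{z+wf_{n-1}}{1+wf_0}\in z+\delta R .
\]
Thus $\tau^*$ is an endomorphism of $R$ inducing the identity on $R/\delta R$. By completeness it is bijective, and $\tau$ is an automorphism of $\Bout$. Its restriction to the subdomain $S\subset\Bout$ is congruent to the identity modulo $\delta$.

\emph{Step 4: the new tube.} Define
\[
\alpha'=\begin{cases}\alpha\circ\sigma\circ G&\text{on }\Bin,\\ \beta\circ G\circ\tau&\text{on }\Bout,\end{cases}
\qquad \beta'=\beta\circ G|_V,\qquad \theta'=(\tau|_S)^{-1}.
\]
On $\Bin\cap\Bout$ we have $G\circ\tau=(\id+f)\circ G$, so the two formulas for $\alpha'$ agree by \eqref{eq:split}. The maps $\alpha'$ and $\beta'$ are \'etale, and $\beta'|_S=\alpha'\circ\theta'$. Hence we have a tube. The map $h=H\circ\sigma^{-1}$ has the required properties.

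Suppose that $(\alpha,\beta,\theta)$ is embedded. Then $\beta'$ is injective, and $\alpha'$ is injective on each of $\Bin$ and $\Bout$. Let $\alpha'(a)=\alpha'(b)$ with $a\in\Bin$ and $b\in\Bout$. Then $G\tau(b)\in S$, so $|p(b)|=1$. Thus $b\in\Bin$ and $a=b$. Finally let $\alpha'(a)=\beta'(b)$ with $a\in B$ and $b\in V$. By \eqref{eq:GV}, $\beta'(b)\notin\alpha(B)$, so $a\in\Bout$. The injectivity of $\beta$ gives $b=\tau(a)\in B\cap V=S$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tube}]
Put $\lambda=t^2$. Apply Lemma \ref{lem:key} repeatedly and keep every $n$-th tube. We obtain \'etale maps $\alpha_k:B\to M$ and maps $g_k:B\to B$ with
\[
\alpha_0=\alpha,\qquad\alpha_k=\alpha_{k+1}\circ g_k,\qquad g_k\equiv H^n\pmod\delta .
\]
The $\alpha_k$ are injective if the original tube is embedded.

Define affine maps by $T_0=\id$ and
\[
T_{k+1}(x)=g_k(T_k(0))+\lambda^{-1}\,d(g_k\circ T_k)_0(x).
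\]
By \eqref{eq:Hn} and induction, $|T_k(0)|\le|\delta|$ and the linear part of $T_k$ lies in $GL_n(K^\circ)$. The map $T_{k+1}^{-1}g_kT_k$ is $\lambda x$ plus terms of degree at least two with coefficients in $K^\circ$. For $\xi\in B$, put $b_k(\xi)=\alpha_k(T_k(\delta\xi))$. Since $\delta=t\lambda$, we get
\[
b_k=b_{k+1}\circ(\lambda e_k),\qquad e_k(\xi)=\xi+tQ_k(\xi),
\]
where $Q_k\in\cO^\circ(B)^n$ vanishes to order at least two at the origin.

The map $e_k^{(i)}(\xi)=\lambda^{-i}e_k(\lambda^i\xi)$ is congruent to the identity modulo $t\lambda^i$. Therefore
\[
\chi_k=\lim_{j\to\infty}\lambda^{-j}(\lambda e_{k+j-1})\circ\dots\circ(\lambda e_k)
=\lim_{j\to\infty}e^{(j-1)}_{k+j-1}\circ\dots\circ e^{(0)}_k
\]
exists and is an automorphism of $B$. It satisfies $\chi_{k+1}\circ(\lambda e_k)=\lambda\chi_k$. It follows that the maps
\[
F(x)=b_k\bigl(\chi_k^{-1}(\lambda^kx)\bigr),\qquad x\in B(|\lambda|^{-k}),
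\]
agree and define an \'etale morphism on $\A^{n,\an}$. It is injective if the $\alpha_k$ are. Its image is $\bigcup_k\alpha_k(B(|\delta|))$. By \eqref{eq:Hn}, $g_1\circ g_0$ maps $B(|t|)$ into $B(|\delta|)$, so the image contains $\alpha(B(|t|))$.
\end{proof}

\section{Very free curves}\label{sec:curves}

From now on $T=T_X(-\log D)$. The following description of maps with fixed contact along $D$ is used here and in Section \ref{sec:jets}; compare \cite{CT}.

\begin{construction}\label{con:W}
Let $C$ be a smooth projective curve and $f:C\to X$ a morphism with $f(C)\not\subset D$. Let $W_f\to X\times C$ be the scheme of isomorphisms between the pullbacks of $\cO_X(D_i)$ and $\cO_C(f^*D_i)$, one for each $i$, which match the canonical sections. If $z_i$ and $\varpi_i$ are local equations of $D_i$ and $f^*D_i$, then $W_f$ is given by $z_i=e_i\varpi_i$ with $e_i$ invertible.

Hence $W_f$ is smooth over $C$, it is the product with $U$ over $C-f^{-1}(D)$, and $D$ and $f^*D$ have the same pullback to it. Its sections are the maps $g:C\to X$ with $g^*D_i=f^*D_i$ for all $i$. The relative tangent bundle along such a section is $g^*T$. So the scheme of sections $\cH_f$ has tangent space $H^0(g^*T)$ at $g$, and is smooth there if $H^1(g^*T)=0$.
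\end{construction}

\begin{lemma}\label{lem:general}
In the situation of Theorem \ref{thm:embed}, after changing $(X,D)$ without changing $U$, there is a log rational curve $\gamma$ over $K$ such that:
\begin{enumerate}
\item $\gamma(\infty)$ lies on at most one component of $D$;
\item every summand of $\gamma^*T$ has degree at least $2$;
\item $\gamma$ is unramified, and is a closed embedding if $n\ge3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with a very free curve $\gamma$. If $\gamma(\infty)\in D_i\cap D_j$ with $i\neq j$, blow up $D_i\cap D_j$ and add the exceptional divisor to the boundary. This does not change $\gamma^*T$ and lowers the sum of the contact orders. Repeating it gives (1). Composing with $u\mapsto u^2$ gives (2).

Let $\cH$ be a smooth connected open neighbourhood of $\gamma$ in $\cH_\gamma$ on which (2) holds. For every subscheme $Z\subset\P^1$ of length two, restriction from $\cH$ to the space of sections of $W_\gamma$ over $Z$ is smooth. So it is a condition of codimension $n$ on $\cH$ to be ramified at a given point mapping to $U$, or to identify two such points. Hence a general member is unramified over $U$, and injective if $n\ge3$. If $\gamma(\infty)\in D$, then by (1) there is a local coordinate along $D$, and its derivative at $\infty$ is nonzero for a general member. Finally $\cH(K)$ is Zariski dense in $\cH$ by the implicit function theorem.
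\end{proof}

\begin{lemma}\label{lem:tube}
Let $\gamma$ be as in Lemma \ref{lem:general}. After multiplying the parameter $u$ by any sufficiently small nonzero constant, there is a tube $(\alpha,\beta,\theta)$ in $U^{\an}$ with $\alpha(u,0)=\gamma(u)$. It is embedded if $\gamma$ is a closed embedding. If $D=\emptyset$, condition $(2)$ may be weakened to ampleness.
\end{lemma}

\begin{proof}
Let $N$ be the image of $\gamma^*T$ in the normal bundle of $\gamma$. It agrees with the normal bundle over $\A^1$, and $N\cong\bigoplus_{i=1}^{n-1}\cO(d_i)$ with $d_i\ge2$; in the last case of the lemma, $d_i\ge1$. Let $s_i$ be a section of the $i$-th summand with divisor $d_i\cdot\infty$. These sections form a frame of the normal bundle over $\A^1$.

The kernel of $\gamma^*T\to N$ is a line bundle containing $T_{\P^1}(-\infty)$, so the $s_i$ lift to $H^0(\gamma^*T)$. Choose an analytic map $y\mapsto\gamma_y$ from a small polydisc to $\cH_\gamma^{\an}$, with $\gamma_0=\gamma$ and with these lifts as its partial derivatives at $0$. Then $a(u,y)=\gamma_y(u)$ takes values in $U^{\an}$ for $u\neq\infty$, and is \'etale along $\A^{1,\an}\times\{0\}$.

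Put $w=1/u$, and let $c$ be the contact order of $\gamma$ with $D$. Choose analytic coordinates $(w,x_1,\dots,x_{n-1})$ on $X$ at $\gamma(\infty)$ in which $\gamma$ is $w\mapsto(w,0)$ and $D$ is
\[
\text{empty if }c=0,\qquad\{w=0\}\text{ if }c=1,\qquad\{x_1+w^c=0\}\text{ if }c\ge2 .
\]
After rescaling, this chart contains the product of $\{|w|\le1\}$ with a polydisc. In the chart, $s_i$ is a vector $s_i(w)$ of functions divisible by $w$. If $c\ge2$, a local section $\xi$ of $\gamma^*T$ satisfies $\xi(x_1+w^c)\in(w^c)$, and so $\xi(x_1)\in(w^{c-1})$. As $d_i\ge2$, the first entry of $s_i(w)$ is then divisible by $w^{c+1}$. For $|w|\le1$ and small $y'$, define
\[
b(w,y')=\Bigl(w,\ \sum_i y_i'\,s_i(w)/w\Bigr).
\]
On $\{w\ne0\}$ this map is \'etale and injective. It takes values in $U^{\an}$ there once $y'$ is small enough, because for $c\ge2$ we then have $|x_1|<|w|^c$.

For small $\varepsilon\in K^*$, put
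\[
\alpha(u,y)=a(u,\varepsilon y)\quad\text{on }B,\qquad
\beta(u,y)=b(1/u,\varepsilon y/u)\quad\text{on }V .
\]
Both maps are \'etale. Along $\{|u|=1,\ y=0\}$, the maps $a(u,y)$ and $b(1/u,y/u)$ agree and induce the same frame $(s_i)$ of the normal bundle. Since $a$ is \'etale, Hensel's lemma over $K\langle u^{\pm1}\rangle$ gives
\[
b(1/u,y/u)=a\bigl(u+O(y),\ y+O(y^2)\bigr),
\]
where the error terms are power series in $y$ over $K\langle u^{\pm1}\rangle$ with positive radius of convergence. Therefore $\beta|_S=\alpha\circ\theta$ with $\theta=\id+O(\varepsilon)$. For small $\varepsilon$ we have a tube.

Now let $\gamma$ be a closed embedding. We use the following consequence of the Nullstellensatz. If a function $g$ on an affinoid vanishes at the common zeros of functions $g_1,\dots,g_s$, then $|g|<1$ wherever all $|g_i|$ are sufficiently small.

Restrict $a$ to the product $P$ of $\{|u|\le1\}$ with a small closed polydisc, on which it is \'etale. The complement of the diagonal in $P\times_XP$ is an affinoid on which the two sets of $y$-coordinates have no common zero. Taking $g=1$ shows that $\alpha$ is injective for small $\varepsilon$. Next consider the fibre product of $a|_P$ and $b$, where $|w|\le1$ and $y'$ lies in a small closed polydisc. It is an affinoid on which $uw-1$ vanishes when $y=y'=0$. So $|uw-1|<1$, and hence $|w|=1$, when $y$ and $y'$ are small. This gives $\beta^{-1}(\alpha(B))=S$ for small $\varepsilon$.
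\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:embed}]
Combine Lemmas \ref{lem:general} and \ref{lem:tube} with Proposition \ref{prop:tube}.
\end{proof}

\section{Vanishing of log tensors}\label{sec:tensors}

\begin{proposition}\label{prop:vanish}
Let $(X,D)$ be a projective log smooth pair of dimension $n$ over $K$, and let $F:\A^{n,\an}\to U^{\an}$ be a morphism which is \'etale at the origin. Then for every line bundle $A$ on $X$, we have $H^0(X,\Omega^1_X(\log D)^{\otimes m}\otimes A)=0$ for $m\gg0$.
\end{proposition}

\begin{proof}
We may assume that $K$ is algebraically closed. Cover $X^{\an}$ by finitely many affinoid domains $X_j$, on each of which $A$ has a frame and $\Omega^1_X(\log D)$ has a frame of forms $dg/g$ with $g\in K(X)^*$. For a section $\omega$ of $\Omega^1_X(\log D)^{\otimes m}\otimes A$, let $\|\omega\|$ be the largest of the supremum norms of its coefficients on the $X_j$.

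Line bundles on $B(r)$, $r\in|K^*|$, are trivial because Tate algebras are factorial. Let $\|F^*\omega\|_r$ be the largest supremum norm on $B(r)$ of a coefficient of $F^*\omega$, with respect to $dx_1,\dots,dx_n$ and a fixed frame of $F^*A$ on $B(r)$. We claim that there are constants $c_r$ and $c$, independent of $m\ge1$ and of $\omega$, with
\begin{equation}\label{eq:two}
\|F^*\omega\|_1\le c_r\,r^{-m}\|\omega\|\quad(r\ge1),\qquad\qquad\|\omega\|\le c^m\|F^*\omega\|_1 .
\end{equation}
Fixing $r>c$ and taking $m$ large then gives $\omega=0$.

For the first inequality, let $\eta_r$ be the Gauss point of $B(r)$. If $g\in K(X)^*$, then $F^*g$ is a quotient of two nonzero analytic functions on $B(r)$. Differentiating power series gives
\[
\bigl|\partial_i(F^*g)/F^*g\bigr|(\eta_r)\le r^{-1}.
\]
The point $F(\eta_r)$ lies in some $X_j$, and supremum norms on $B(r)$ are attained at $\eta_r$. So $\|F^*\omega\|_r\le c_r'r^{-m}\|\omega\|$, where $c'_r$ compares the frames of $A$. Restricting to $B(1)$ proves the inequality.

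For the second, use $F$ to identify a small polydisc $P\subset B(1)$ with a neighbourhood of $F(0)$. The norm $\|\omega\|$ is attained on the union of the Shilov boundaries of the $X_j$, which is a finite set. So it suffices to bound the coefficients of $\omega$ at one such point $\xi$. After an extension of $K$, which does not change the norms, we may represent $\xi$ by a $K$-point different from $F(0)$.

Choose a smooth connected projective curve $\Gamma\to X$ with points $\xi'$ over $\xi$ and $o$ over $F(0)$. The curve $\Gamma-\{o\}$ is affine. So the vectors dual to the given frames at $\xi$ extend to sections $v_1,\dots,v_n$ of $T$ and $v_0$ of $A^{-1}$ on $\Gamma-\{o\}$. The coefficients of $\omega$ at $\xi$ are the values at $\xi'$ of the regular functions
\[
h=\langle\omega,\ v_{i_1}\otimes\dots\otimes v_{i_m}\otimes v_0\rangle .
\]
Take a finite map $\phi:\Gamma-\{o\}\to\A^1$, and $\rho\in|K^*|$ so large that $|\phi(\xi')|\le\rho$ and $\{|\phi|\ge\rho\}$ maps into $P$. The maximum of $|h|$ on $\{|\phi|\le\rho\}$ is attained on the affinoid $\{|\phi|=\rho\}$. There the $v_i$ have bounded coefficients in the frames used on $P$. Hence $|h(\xi')|\le c^m\|F^*\omega\|_1$.
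\end{proof}

\section{From tensors to curves}\label{sec:jets}

In this section we work over $\C$, until the proof of Theorem \ref{thm:main}. We use the following lemma of Chen and Tseng, which they adapt from a recent proof of the Miyaoka--Mori criterion. It follows from the computation of an intersection number on a weighted projective bundle of jets. Put $h_k=1+\frac12+\dots+\frac1k$.

\begin{lemma}[{\cite[\S2.3]{CT}}]\label{lem:CT}
Let $W\to C$ be a separated morphism of finite type to a smooth projective curve. Suppose that it is smooth of relative dimension $r$ along a section $s$, and that $\mu=\deg s^*T_{W/C}>0$. For every $k\ge2$ there are a finite cover $\rho:C'\to C$ by a smooth connected curve, a line bundle $L$ on $C'$ with
\[
\frac{\deg L}{\deg\rho}>\frac{\mu h_k}{2rk},
\]
and a $C$-morphism $j$ to $W$ from the $k$-th infinitesimal neighbourhood of the zero section of $L$, which extends $s\circ\rho$ and is nonconstant on the generic fibre over $C'$.
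\end{lemma}

\begin{proposition}\label{prop:curves}
A complex projective log smooth pair of dimension $n\ge2$ which satisfies condition $(3)$ of Theorem \ref{thm:main} has a very free log rational curve.
\end{proposition}

\begin{proof}
Suppose that it has none. Embed $X\subset\P^N$ and put $A=\cO_X(1)$. Choose forms $P_1,\dots,P_l$ of positive degree generating the ideal sheaf of $D$, and let $d$ bound their degrees and the degrees of a set of equations of $X$.

\emph{Step 1: tangent directions.} Let $\cC_k$ be the closure, in the bundle of lines in $T_U$, of the set of tangent directions of log rational curves of degree at most $k$ at finite parameter values. These curves form finitely many families of finite type, each with fixed contact orders. Suppose that $\cC_k$ is the whole bundle. Since the parameter can be translated and rescaled, one of the families dominates $T_U$ by $\gamma\mapsto\gamma'(0)$. By generic smoothness, $H^0(\gamma^*T)\to\gamma^*T\otimes\cO/(u^2)$ is then onto for a general member. That member is very free, a contradiction. So for very general $x\in U$, the fibre $\cC_{k,x}$ is a proper closed subset for every $k$.

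\emph{Step 2: a curve on which $T$ is positive.} Let $\pi:Y\to X$ be the bundle of lines in $T^{\oplus n}$. Then $\pi_*\cO_Y(m)$ is a direct summand of a sum of copies of $\Omega^1_X(\log D)^{\otimes m}$. If $\cO_Y(1)$ were pseudoeffective, a fixed twist of $\cO_Y(m)$ would have nonzero sections for all $m\ge1$ \cite[Cor.~V.1.4]{Nak}. This is excluded by (3). By \cite[Theorem 0.2]{BDPP}, $\cO_Y(1)$ has negative degree on a covering family of curves.

Take a member through a point of $Y$ representing a basis of $T_x$, with $x$ very general. Its normalization gives a map $f:C\to X$ through $x$, a line bundle $M$ of degree $\mu\ge1$ on $C$, and an injection $M^{\oplus n}\to f^*T$. Put $a=\deg f^*A$, and fix $k\ge2$ with
\begin{equation}\label{eq:k}
\mu h_k>2(n+1)ad .
\end{equation}

\emph{Step 3: removing the positivity along $\cC_k$.} Choose $\mu$ distinct general points $b_1,\dots,b_\mu\in C$. At these points $M^{\oplus n}=f^*T_X$, and we can choose lines $\ell_i$ in the fibres which do not belong to $\cC_k$. Let $E\subset M^{\oplus n}$ be the sheaf of sections whose value at each $b_i$ lies in $\ell_i$. Then
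\[
\deg E=n\mu-(n-1)\mu=\mu .
\]
Let $\rho:C'\to C$ be a finite cover, and let $L'\subset\rho^*E$ be an invertible subsheaf whose general fibre belongs to $\cC_k$. Its saturation $\overline{L'}$ in $\rho^*M^{\oplus n}$ has degree at most $\mu\deg\rho$. Since $\cC_k$ is closed, the fibres of $\overline{L'}$ over $b_i$ differ from $\ell_i$. So $L'\subset\overline{L'}(-\sum\rho^*b_i)$, and
\begin{equation}\label{eq:neg}
\deg L'\le0 .
\end{equation}

We next realize $E$ as a relative tangent bundle. Start with $W_f$ and the section given by $f$, and pass from $f^*T$ to $E$ through subsheaves of colength one. Each step is given by a hyperplane in the tangent space of one fibre. Blow up a hypersurface of that fibre which is smooth at the section and tangent to this hyperplane. The section lifts, the result is smooth along the lift, and its relative tangent bundle there is the given subsheaf. We obtain $W'\to W_f$, an isomorphism over the generic point of $C$, with relative tangent bundle $E$ along the section.

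Let $W\to W'$ be the $\mathbb G_m$-torsor of isomorphisms between the pullbacks of $A$ and of $f^*A$. The identity gives a section $s$, and
\begin{equation}\label{eq:ext}
0\to\cO_C\to s^*T_{W/C}\to E\to0 .
\end{equation}
On $W$, the homogeneous coordinates $x_0,\dots,x_N$ become sections of the pullback of $f^*A$.

\emph{Step 4: the jet is a log rational curve.} This step follows \cite{CT}. Apply Lemma \ref{lem:CT} with $r=n+1$. By \eqref{eq:k}, $\deg L/\deg\rho>ad/k$. Write $j^*x_i=\sum_{q\le k}x_{iq}u^q$, where $u$ is a local fibre coordinate on $L$. The coefficient $x_{iq}$ is a global section of $\rho^*f^*A\otimes L^{-q}$, so it vanishes for $q\ge k/d$. Let $x(u)$ be the resulting vector of polynomials. For every form $P$ of degree at most $d$, the polynomial $P(x(u))$ has degree less than $k$, and is therefore determined by $j^*P$. In particular $x(u)$ satisfies the equations of $X$.

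Let $b\in C'$, and let $\varpi$ be a local equation of $\rho^*f^*D$ at $b$. Since $D$ and $f^*D$ have the same pullback to $W$, we have $P_i(x(u))=\varpi Q_i(u)$ with $Q_i\in\cO_{C',b}[u]$, and some $Q_i(0)$ is a unit. Let $Q$ be the greatest common divisor of the $P_i(x(u))$ over $\C(C')$, normalized by $Q(0)=1$. By Gauss's lemma its coefficients are regular at $b$. So the coefficient of $u^q$ is a global section of $L^{-q}$, which forces $Q=1$. Hence, over a general point of $C'$, the vector $x(u)$ defines a morphism $\A^1\to U$ whose extension to $\P^1$ has degree less than $k$.

Let $q\ge1$ be the lowest order at which $j$ is nonconstant. The term of order $q$ is a nonzero map $L^q\to\rho^*s^*T_{W/C}$. Because $\deg L>0$, it does not factor through the trivial subbundle in \eqref{eq:ext}. So it gives a nonzero map $L^q\to\rho^*E$. At a general point of $C'$ this is the leading term of the curve just constructed. That curve is therefore nonconstant, and the direction of its leading term is a limit of its tangent directions, so lies in $\cC_k$. This contradicts \eqref{eq:neg} with $L'=L^q$.
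\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorem \ref{thm:embed} gives $(1)\Rightarrow(2)$, and Proposition \ref{prop:vanish} gives $(2)\Rightarrow(3)$. Condition (3) and the existence of a very free curve are unaffected by extensions of algebraically closed fields. So we may prove $(3)\Rightarrow(1)$ over $\C$, where it is Proposition \ref{prop:curves}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:proj}]
In both parts, an open copy of $\A^{n,\an}$ implies geometric rational connectedness by Propositions \ref{prop:vanish} and \ref{prop:curves}; for curves the first of these suffices. It also gives a $K$-point.

For the converse in (1), a smooth projective rational curve or surface contains a Zariski open affine space. If $n\ge3$, any finite set of points lies on an embedded very free curve \cite[IV.3.9]{Kol96}. Choose the parameter so that these points have $|u|\le|t|$, and apply Lemma \ref{lem:tube} and Proposition \ref{prop:tube}. In (2), a $K$-point lies on a very free curve defined over $K$ \cite[Theorem 1.4]{Kol99}, and Theorem \ref{thm:embed} applies.
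\end{proof}

\section{An example}\label{sec:eg}

For affine varieties, Theorem \ref{thm:main} is a statement about solving equations in entire functions.

\begin{proposition}\label{prop:eg}
Let $K$ be algebraically closed of characteristic zero, and let $P(x_0,\dots,x_n)$ be a nonsingular form of degree $d\le n$, where $n\ge3$. There are entire functions $F_0,\dots,F_n$ of $z_1,\dots,z_n$ such that:
\begin{enumerate}
\item $P(F_0,\dots,F_n)=1$;
\item $F=(F_0,\dots,F_n)$ is an open immersion into $\{P=1\}^{\an}$;
\item $F$ pulls back the volume form $dx_1\wedge\dots\wedge dx_n/(\partial P/\partial x_0)$ to $dz_1\wedge\dots\wedge dz_n$.
\end{enumerate}
For $n=d=3$, no polynomials satisfy $(1)$ and $(2)$.
\end{proposition}

\begin{proof}
The projective closure of $\{P=1\}$ is smooth, and its boundary is the smooth Fano hypersurface $\{P=0\}\subset\P^n$. The complement of a smooth ample rationally connected divisor of dimension at least two is log rationally connected \cite[Theorem 1.5]{CZ}. So Theorem \ref{thm:main} gives (1) and (2). The volume form pulls back to $dz_1\wedge\dots\wedge dz_n$ times an entire function without zeros. Such a function is constant, and rescaling $z_1$ gives (3). A polynomial solution of (1) and (2) would be birational, whereas smooth cubic threefolds are not rational \cite{CG}.
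\end{proof}

\end{document}
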